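\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hphi}{\widehat{\phi}}
\newcommand{\MI}{\mathcal{I}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Solutions of the Selberg trace formula with large oscillation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $A>0$ we construct a sequence of eigenvalues and a sequence of lengths that satisfy the Selberg trace formula for area $A$ exactly and have extremal oscillation. There are no exceptional eigenvalues, the prime geodesic counting function satisfies $\psi(x)=x+\Omega_{\pm}(x^{3/4})$, and infinitely many eigenvalues $1/4+T^{2}$ have multiplicity $(A/2+o(1))T/\log T$. Hence the classical remainders in the prime geodesic theorem and in Weyl's law cannot be improved by means of the trace formula alone, even if one uses that all multiplicities are non-negative integers. We also show that the level spacings of a solution can be prescribed, and that the bounds $2\log g+O(1)$ for the systole and $O(g^{2}/\log g)$ for the kissing number are attained by solutions. The main tool is a fixed point argument that turns solutions with real weights into exact solutions with integer weights.
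\end{abstract}

\maketitle

\section{Introduction}

In \cite{Selberg}, A.~Selberg found an exact relation between the Laplace spectrum and the length spectrum of a closed orientable hyperbolic surface. Let $A$ be the area, let $\lambda_{j}=1/4+r_{j}^{2}$ be the eigenvalues, and let $\ell_{n}$ be the lengths of the unoriented primitive closed geodesics. By a \emph{test function} we mean a real even $\phi\in C_{c}^{\infty}(\R)$, and we write $\hphi(r)=\int_{\R}\phi(u)\e^{-\I ru}\dif u$. The trace formula states that, for every test function,
\begin{equation}
\label{eq: trace}
\sum_{j=0}^{\infty}\hphi(r_{j})=\frac{A}{2\pi}\int_{0}^{\infty}\hphi(r)\,r\tanh(\pi r)\dif r+\sum_{n=1}^{\infty}\sum_{k=1}^{\infty}\frac{\ell_{n}\,\phi(k\ell_{n})}{\sinh(k\ell_{n}/2)}.
\end{equation}
Its two basic applications concern the counting functions
\[
\psi(x)=2\sum_{k\ell_{n}\le\log x}\ell_{n},\qquad N(T)=\#\{j:\lambda_{j}\le 1/4+T^{2}\}.
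\]
If $\lambda_{1}\ge1/4$, then
\begin{equation}
\label{eq: classical}
\psi(x)=x+O(x^{3/4}),\qquad N(T)=\frac{A}{4\pi}T^{2}+O\Bigl(\frac{T}{\log T}\Bigr).
\end{equation}
Eigenvalues in $(0,1/4)$ only add explicit terms to the first formula. We refer to H.~Huber \cite{Huber}, D.~Hejhal \cite{Hejhal}, B.~Randol \cite{Randol1977,Randol1978}, and P.~B\'erard \cite{Berard}. The exponent $3/4$ is expected to be far from the truth, and it has been lowered for arithmetic surfaces with the help of additional tools \cite{Iwaniec,Koyama}. Improving the orders of magnitude in \eqref{eq: classical} for all surfaces is a long-standing problem.

In this article we decide whether such an improvement can follow from \eqref{eq: trace}. In the manner of A.~Beurling's theory of generalized primes \cite{Beurling}, we discard the surface and keep the formula. A \emph{Selberg system of area $A>0$} is a pair of unbounded sequences
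\[
0=\lambda_{0}<\lambda_{1}\le\lambda_{2}\le\dotsb,\qquad 0<\ell_{1}\le\ell_{2}\le\dotsb
\]
such that $N(T)$ grows at most polynomially and \eqref{eq: trace} holds for all test functions.

\begin{problem}
\label{prob: main}
Are the estimates \eqref{eq: classical} best possible for Selberg systems? Does every Selberg system come from a hyperbolic surface?
\end{problem}

The first question is the counterpart for geodesics of the one answered by H.~G.~Diamond, H.~L.~Montgomery, and U.~M.~A.~Vorhauer \cite{DMV}, who proved that the de la Vall\'ee Poussin remainder is optimal for Beurling primes. The second asks for a converse theorem. A.~Adve \cite{Adve} has obtained such a theorem for a different set of equations, those of the conformal bootstrap, which also involve triple products of automorphic forms.

The usual proofs of \eqref{eq: classical} use only that the multiplicities on both sides of \eqref{eq: trace} are non-negative. That they are all integers is a nonlinear constraint, and one might hope that it forces further cancellation. Our main result shows that it does not. We write $m(T)$ for the multiplicity of the eigenvalue $1/4+T^{2}$. The notation $f=\Omega_{\pm}(h)$ means that $\limsup f/h>0$ and $\liminf f/h<0$.

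\begin{theorem}
\label{th: oscillation}
For every $A>0$ there is a Selberg system of area $A$, with $\lambda_{1}\ge1/4$ and with pairwise distinct lengths, such that
\begin{equation}
\label{eq: omega psi}
\psi(x)=x+\Omega_{\pm}(x^{3/4})
\end{equation}
and
\begin{equation}
\label{eq: omega m}
\limsup_{T\to\infty}\frac{m(T)\log T}{T}=\frac{A}{2}.
\end{equation}
In particular, $N(T)-AT^{2}/(4\pi)$ is not $o(T/\log T)$.
\end{theorem}

The length spectrum of a closed hyperbolic surface has unbounded multiplicity \cite{Randol1980}. So these systems come from no surface, even when $A=4\pi(g-1)$ with an integer $g\ge2$. Together with the following upper bounds, Theorem \ref{th: oscillation} settles Problem \ref{prob: main}. The bounds are proved by the classical arguments, which we give in Appendix \ref{appendix} in order to show that no geometry is involved.

\begin{theorem}
\label{th: upper}
Every Selberg system of area $A$ with $\lambda_{1}\ge1/4$ satisfies \eqref{eq: classical} and $m(T)\le(A/2+o(1))T/\log T$.
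\end{theorem}

Our method applies to two other questions that are commonly studied through the trace formula. The first concerns level spacings. According to the conjecture of O.~Bohigas, M.-J.~Giannoni, and C.~Schmit \cite{BGS}, the normalized eigenvalue gaps of a generic surface follow random matrix statistics. For Selberg systems the gaps can be prescribed one by one, subject only to a bound on their long-range fluctuations. This remains so if one requires distinct lengths and a square root remainder in the prime geodesic theorem.

\begin{theorem}
\label{th: spacings}
Let $A>0$ and let $(y_{j})_{j\ge1}$ be a non-decreasing positive sequence with
\begin{equation}
\label{eq: ruler}
y_{j}=j+o(j^{1/4}).
\end{equation}
There is a Selberg system of area $A$, with $\lambda_{1}\ge 1/4$ and with pairwise distinct lengths, such that $\psi(x)=x+O(\sqrt{x}\log^{10}x)$ and, as $j\to\infty$,
\[
\frac{A}{4\pi}(\lambda_{j+1}-\lambda_{j})=\bigl(1+O(j^{-1/6})\bigr)(y_{j+1}-y_{j}).
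\]
\end{theorem}

The second question concerns large genus $g$. The systole $\ell_{1}$ of a surface is at most $2\log g+O(1)$, and H.~Parlier \cite{Parlier} proved that its multiplicity, the kissing number, is $O(g^{2}/\log g)$. M.~Fortier Bourque and B.~Petri \cite{FBP} derived bounds of both forms from \eqref{eq: trace} by linear programming. The classical arithmetic examples give only $\frac43\log g-O(1)$ and $g^{4/3-\eps}$, respectively \cite{BuserSarnak,Schmutz}. For Selberg systems the upper bounds are the correct ones.

\begin{theorem}
\label{th: systole}
There are absolute constants $c,C>0$ such that, for every sufficiently large $A$, some Selberg system of area $A$ has $\lambda_{1}\ge1/4$,
\[
\ell_{1}\ge2\log A-C,\qquad\text{and}\qquad\#\{n:\ell_{n}=\ell_{1}\}\ge\frac{cA^{2}}{\log A}.
\]
\end{theorem}

To prove these theorems we first construct solutions with real weights and then discretize them. This order of work is standard for Beurling primes. Sparse oscillating perturbations of a prime measure were used in \cite{DMV} and by F.~Broucke, G.~Debruyne, and J.~Vindas \cite{BDV}, and rounding a distribution function to obtain generalized primes goes back to Diamond \cite{Diamond}. Rounding a smoothed spectral counting function is a known rule for approximating eigenvalues in physics \cite{AMSS,BogomolnyKeating}. In all these works the rounding error is tolerated. Here both sides must be rounded and \eqref{eq: trace} must still hold exactly. We achieve this in Theorem \ref{th: discretization}, by making each side absorb the rounding error of the other. Exact identities between two sets of nodes on opposite sides of the Fourier transform are also constructed in \cite{KNS}, but there the weights are not required to be integers.

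We stress that our theorems describe the limits of the trace formula. They say nothing about the true size of the remainders for actual surfaces. We also do not know whether the system of a given surface is a limit of non-geometric systems.

\section{Setup and overview of the construction}
\label{sec: setup}

For $\ell>0$ put
\[
W\phi(\ell)=\sum_{k=1}^{\infty}\frac{\ell\,\phi(k\ell)}{\sinh(k\ell/2)},\qquad D(\ell,r)=\sum_{k=1}^{\infty}\frac{\ell\cos(k\ell r)}{\sinh(k\ell/2)}.
\]
A \emph{weighted system of area $A$} is a pair $(\sigma,\nu)$ of non-negative Radon measures on $[0,\infty)$ such that $\sigma[0,r]\ll(1+r)^{2}$, the measure $\nu$ vanishes near $0$, and
\begin{equation}
\label{eq: weighted}
\hphi(\I/2)+\int\hphi\dif\sigma=\frac{A}{2\pi}\int_{0}^{\infty}\hphi(r)\,r\tanh(\pi r)\dif r+\int W\phi\dif\nu
\end{equation}
for all test functions. If $\sigma$ and $\nu$ are infinite sums of unit point masses, this is a Selberg system with $\lambda_{1}\ge1/4$. We set
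\[
\psi_{\nu}(\e^{u})=2\sum_{k\ge1}\int_{[0,u/k]}\ell\dif\nu(\ell).
\]

For a test function $\phi$ we have
\begin{equation}
\label{eq: cosine}
\hphi(r)=2\int_{0}^{\infty}\phi(u)\cos(ru)\dif u,\qquad\phi(u)=\frac1\pi\int_{0}^{\infty}\hphi(r)\cos(ru)\dif r,
\end{equation}
and therefore
\begin{equation}
\label{eq: kernel}
\hphi(\I/2)=\int_{0}^{\infty}2\cosh(u/2)\phi(u)\dif u,\qquad W\phi(\ell)=\frac1\pi\int_{0}^{\infty}\hphi(r)D(\ell,r)\dif r.
\end{equation}
Thus a single length $\ell$ adds $D(\ell,r)/\pi$ to the spectral density. A short length adds a large amount at low frequencies and never removes much.

\begin{lemma}
\label{lem: short}
We have $D(\ell,r)\ge-2$ for all $\ell>0$ and $r\ge0$. Moreover, $D(\ell,r)\to\infty$ as $\ell\to0$, uniformly for $r$ in bounded sets.
\end{lemma}

\begin{proof}
Since $1/\sinh(x/2)=2\sum_{m\ge0}\e^{-(m+1/2)x}$,
\[
D(\ell,r)=\sum_{m=0}^{\infty}2\ell\Re\frac{z_{m}}{1-z_{m}},\qquad z_{m}=\e^{-(m+1/2+\I r)\ell}.
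\]
For $|z|<1$ we have $\Re(z/(1-z))\ge-|z|$. So the sum over any set of indices $m$ is at least $-\ell/\sinh(\ell/2)\ge-2$. As $\ell\to0$, the $m$-th term tends to $2\Re(m+1/2+\I r)^{-1}$, uniformly for bounded $r$. The series of these limits diverges to $+\infty$, also uniformly for bounded $r$.
\end{proof}

Next we invert $W$. Let $\mu$ be the M\"obius function. For a locally bounded measurable function $G$ on $[0,\infty)$ that vanishes near $0$, define
\[
\MI G(u)=\sum_{k=1}^{\infty}\frac{\mu(k)}{k^{2}}P(u/k),\qquad\text{where}\quad P(u)=\frac{\sinh(u/2)}{u}G(u).
\]
The sum is finite for each $u$. If $G$ vanishes on an interval starting at $0$, so does $\MI G$.

\begin{lemma}
\label{lem: inverse}
For every bounded Borel function $\phi$ with compact support,
\begin{equation}
\label{eq: inverse}
\int_{0}^{\infty}W\phi(\ell)\,\MI G(\ell)\dif\ell=\int_{0}^{\infty}\phi(u)G(u)\dif u.
\end{equation}
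Suppose that $u_{0}\ge3$, that $G=0$ on $[0,u_{0})$, and that $\cosh(u/2)\le G(u)\le3\cosh(u/2)$ for $u\ge u_{0}$. Then
\begin{equation}
\label{eq: density}
\frac25\,\frac{\sinh u}{u}\le\MI G(u)\le\frac85\,\frac{\sinh u}{u},\qquad u\ge u_{0}.
\end{equation}
\end{lemma}

\begin{proof}
After the substitutions $u=k\ell$, the left side of \eqref{eq: inverse} becomes
\[
\int_{0}^{\infty}\frac{u\,\phi(u)}{\sinh(u/2)}\sum_{k\ge1}\frac{\MI G(u/k)}{k^{2}}\dif u.
\]
The inner sum equals $P(u)$ by M\"obius inversion.

For \eqref{eq: density}, put $P_{0}(u)=(\sinh u)/u$. This function increases, and $P_{0}/2\le P\le3P_{0}/2$ on $[u_{0},\infty)$. The terms with $k\ge2$ in $\MI G(u)$ vanish unless $u\ge6$. In that case their sum has absolute value at most
\[
\frac32\Bigl(\frac{\pi^{2}}{6}-1\Bigr)P_{0}(u/2)\le\frac{P_{0}(u)}{\cosh(u/2)}\le\frac{P_{0}(u)}{10}.\qedhere
\]
\end{proof}

The natural densities of $\sigma$ and $\nu$ have orders $r$ and $\e^{u}/u$. The following theorem says that a weighted system can be made discrete as soon as it dominates much smaller densities.

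\begin{theorem}
\label{th: discretization}
There is an absolute constant $C_{0}\ge3$ with the following property. Let $(\sigma,\nu)$ be a weighted system of area $A$. Suppose that $\nu=\nu_{0}+\nu_{1}$, where $\nu_{0}$ is a finite, possibly empty, sum of unit point masses and $\nu_{1}\ge0$ is supported in $[2,\infty)$. Assume that, for some $U\ge C_{0}$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\nu_{1}[0,u]\le\e^{u}$ for all $u\ge0$; \label{H1}
\item $\mathrm{d}\nu_{1}\ge\e^{2u/3}\dif u$ on $[U,\infty)$; \label{H2}
\item $\mathrm{d}\sigma\ge C_{0}U(1+r)^{2/3}\dif r$ on $[0,\infty)$. \label{H3}
\end{enumerate}
Let $(y_{j})$ be as in Theorem \ref{th: spacings}, and put $Y(t)=\#\{j:y_{j}\le t\}$. Then there are measurable functions
\[
a(r)\ll U(1+r)^{2/3},\qquad b(u)\ll u^{9}\e^{u/2},\qquad b=0\text{ on }[0,U],
\]
for which
\begin{equation}
\label{eq: MB}
M(r)=\sigma[0,r]+\int_{0}^{r}a(s)\dif s,\qquad B(u)=\nu_{1}[0,u]+\int_{0}^{u}b(v)\dif v
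\end{equation}
are strictly increasing and non-decreasing, respectively, and there is a Selberg system of area $A$ with $\lambda_{1}\ge1/4$ such that
\begin{align}
\#\{j\ge1:r_{j}\le r\}&=Y(M(r))&&\text{for all large }r,\label{eq: count r}\\
\#\{n:\ell_{n}\le u\}&=\nu_{0}[0,u]+\lfloor B(u)\rfloor&&\text{for all }u\ge0,\label{eq: count l}\\
\psi(x)&=\psi_{\nu}(x)+O(\sqrt{x}\log^{10}x).\label{eq: psi transfer}
\end{align}
\end{theorem}

In Sections \ref{sec: fixed} and \ref{sec: large} we construct weighted systems that satisfy these hypotheses, and we deduce Theorems \ref{th: oscillation}, \ref{th: spacings}, and \ref{th: systole}. Condition \ref{H3} requires a large parameter. In Section \ref{sec: fixed} it is supplied by one short length, and in Section \ref{sec: large} by the area. The proof of Theorem \ref{th: discretization} occupies Section \ref{sec: discretization}.

\section{The weighted examples of fixed area}
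\label{sec: fixed}

In this section $A>0$ is fixed, and implied constants may depend on it.

\subsection{The basic example}
Let $G_{0}(u)=2\cosh(u/2)$ for $u\ge3$ and $G_{0}(u)=0$ otherwise. Put
\[
n_{0}(r)=\frac{A}{2\pi}r\tanh(\pi r)-\frac2\pi\int_{0}^{3}\cosh(u/2)\cos(ru)\dif u=\frac{Ar}{2\pi}+O(1).
\]
Let $\tau$ be a signed measure on $[0,\infty)$ with $|\tau|[0,r]\ll(1+r)^{2}$, and let $G$ be locally bounded. We write $\tau\leftrightarrow G$ if
\[
\int\hphi\dif\tau=\int_{0}^{\infty}\phi(u)G(u)\dif u
\]
for all test functions.

\begin{lemma}
\label{lem: basic}
Suppose that $\tau\leftrightarrow G$ and $|G|\le G_{0}/2$. Suppose also that $\mathrm{d}\tau\ge q(r)\dif r$, where $q$ is locally bounded and $n_{0}(r)+q(r)\ge r^{3/4}$ for all large $r$. Then, for sufficiently small $\ell_{*}\in(0,1)$,
\[
\mathrm{d}\sigma=\mathrm{d}\tau+\Bigl(n_{0}(r)+\frac{D(\ell_{*},r)}{\pi}\Bigr)\dif r,\qquad\mathrm{d}\nu=\delta_{\ell_{*}}+\MI(G_{0}+G)(u)\dif u
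\]
is a weighted system that satisfies the hypotheses of Theorem \ref{th: discretization}. The resulting Selberg systems have pairwise distinct lengths, and
\begin{equation}
\label{eq: psi basic}
\psi(\e^{u})=\e^{u}+\int_{0}^{u}2\sinh(v/2)G(v)\dif v+O(u^{10}\e^{u/2}).
\end{equation}
\end{lemma}

\begin{proof}
The identity \eqref{eq: weighted} follows from \eqref{eq: cosine}, \eqref{eq: kernel}, and \eqref{eq: inverse}. Take $\nu_{0}=\delta_{\ell_{*}}$. By \eqref{eq: density}, the measure $\nu_{1}$ is non-negative and satisfies \ref{H1} and \ref{H2} with an absolute constant $U\ge C_{0}$.

Since $D\ge-2$, condition \ref{H3} holds for $r\ge r^{*}$, where $r^{*}$ does not depend on $\ell_{*}$. By Lemma \ref{lem: short} it also holds on $[0,r^{*}]$ once $\ell_{*}$ is small. For fixed $\ell_{*}$ the function $D(\ell_{*},\cdot)$ is bounded, so $\sigma[0,r]\ll(1+r)^{2}$.

The function $B$ in \eqref{eq: MB} is continuous and vanishes on $[0,3]$. Hence the lengths given by \eqref{eq: count l} are distinct. Finally, apply \eqref{eq: inverse} to $\phi(v)=2\sinh(v/2)\mathbf{1}_{[0,u]}(v)$. This gives
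\[
\psi_{\nu}(\e^{u})=\int_{0}^{u}2\sinh(v/2)\bigl(G_{0}(v)+G(v)\bigr)\dif v+O(u).
\]
The term $G_{0}$ contributes $\e^{u}+O(1)$, so \eqref{eq: psi basic} follows from \eqref{eq: psi transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: spacings}]
Use Lemma \ref{lem: basic} with $\tau=0$ and $G=0$, and apply Theorem \ref{th: discretization} with the given sequence $(y_{j})$. The estimate for $\psi$ is \eqref{eq: psi basic}. The function $M$ is strictly increasing and locally absolutely continuous, with $M'(r)=Ar/(2\pi)+O(r^{2/3})$ for almost all $r\ge1$. By \eqref{eq: count r}, we have $M(r_{j})=y_{j}$ for large $j$. Thus $r_{j}\asymp\sqrt{j}$ and
\[
y_{j+1}-y_{j}=\int_{r_{j}}^{r_{j+1}}M'(r)\dif r=\bigl(1+O(r_{j}^{-1/3})\bigr)\frac{A}{4\pi}(r_{j+1}^{2}-r_{j}^{2}).\qedhere
\]
\end{proof}

\subsection{The oscillating blocks}
For $k\ge1$ set
\[
T_{k}=\exp(4^{k}),\qquad R_{k}=T_{k}^{2},\qquad v_{k}=4\log T_{k}.
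\]
Note that $T_{k+1}=R_{k}^{2}$. We use two families of perturbations.

The first family makes $\psi$ oscillate. Fix a real odd smooth function $\kappa\neq0$ supported in $[-1,1]$. For a small $\eps>0$, put
\[
E_{k}(u)=\eps T_{k}^{2}\,\kappa'\bigl(T_{k}(u-v_{k})\bigr),\qquad p_{k}(r)=\frac1\pi\int_{0}^{\infty}E_{k}(u)\cos(ru)\dif u.
\]
Then $p_{k}(r)\dif r\leftrightarrow E_{k}$ by \eqref{eq: cosine}. Since $\widehat\kappa(0)=0$,
\begin{equation}
\label{eq: pk}
|p_{k}(r)|\le\frac{\eps r}{\pi}\,|\widehat\kappa(r/T_{k})|\ll\eps r\min\Bigl(\frac{r}{T_{k}},\frac{T_{k}}{r}\Bigr).
\end{equation}
The $E_{k}$ have disjoint supports in $[3,\infty)$, and $T_{k}^{2}=\e^{v_{k}/2}$. We may therefore fix $\eps$ so that
\begin{equation}
\label{eq: first family}
\sum_{k}|E_{k}(u)|\le\frac{G_{0}(u)}{4},\qquad\sum_{k}|p_{k}(r)|\le\frac{Ar}{4\pi}.
\end{equation}

The second family gathers almost all the spectral mass near $R_{k}$ on an arithmetic progression. Fix a test function $\rho\ge0$ supported in $[-1/2,1/2]$ with integral $1$, and let $w=\widehat\rho^{\,2}$. Then $w$ is an even Schwartz function, $0\le w\le w(0)=1$, and $\widehat w$ is supported in $[-1,1]$. With a large constant $C_{1}>0$, put
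\[
L_{k}=2\log R_{k}+C_{1},\qquad c_{k}=\frac{AR_{k}}{2\pi}\Bigl(1-\frac{1}{\log R_{k}}\Bigr).
\]
Define a finite signed measure $\tau_{k}$ on $[0,\infty)$ by
\[
\int f\dif\tau_{k}=\frac{2\pi c_{k}}{L_{k}}\sum_{n\in\Z}w\Bigl(\frac{2\pi n}{L_{k}}\Bigr)f\Bigl(\Bigl|R_{k}+\frac{2\pi n}{L_{k}}\Bigr|\Bigr)-c_{k}\int_{\R}w(y)f(|R_{k}+y|)\dif y.
\]
Take $f(r)=2\cos(ru)$ with $u\ge0$ and apply Poisson summation. The term of frequency zero cancels the integral, and we obtain $\tau_{k}\leftrightarrow F_{k}$, where
\begin{equation}
\label{eq: Fk}
F_{k}(u)=2c_{k}\cos(R_{k}u)\sum_{m\ge1}\widehat w(u-mL_{k}).
\end{equation}
The function $F_{k}$ vanishes for $u<L_{k}-1$, and $F_{k}\ll R_{k}=\e^{(L_{k}-C_{1})/2}$ with a constant independent of $C_{1}$. We may therefore fix $C_{1}$ so that
\begin{equation}
\label{eq: second family}
\sum_{k}|F_{k}(u)|\le\frac{G_{0}(u)}{4}.
\end{equation}

Now set
\[
\mathrm{d}\tau=\sum_{k}\bigl(p_{k}(r)\dif r+\mathrm{d}\tau_{k}\bigr),\qquad G=\sum_{k}(E_{k}+F_{k}).
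\]

\begin{lemma}
\label{lem: blocks}
The pair $(\tau,G)$ satisfies the hypotheses of Lemma \ref{lem: basic}.
\end{lemma}

\begin{proof}
The total variation of $\tau_{k}$ is $O(R_{k})$, and $|\tau_{k}|[0,R_{k}/2]\ll R_{k}^{-1}$. Together with \eqref{eq: first family}, this shows that the total variations on $[0,r]$ of all the terms of $\tau$ add up to $O((1+r)^{2})$. Hence the relations above can be summed, and $\tau\leftrightarrow G$. By \eqref{eq: first family} and \eqref{eq: second family}, we have $|G|\le G_{0}/2$.

The atoms of $\tau$ are positive, and its absolutely continuous part has density
\[
q(r)=\sum_{k}p_{k}(r)-\sum_{k}c_{k}\bigl(w(r-R_{k})+w(r+R_{k})\bigr).
\]
Since $w(y)\ll y^{-4}$, the terms in which the argument of $w$ exceeds $\sqrt{R_{k}}$ in absolute value contribute $O(1)$ in total. If $|r-R_{k}|>\sqrt{R_{k}}$ for all $k$, then $n_{0}(r)+q(r)\ge Ar/(4\pi)-O(1)$.

Otherwise $|r-R_{k}|\le\sqrt{R_{k}}$ for exactly one $k$. By \eqref{eq: pk},
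\[
\sum_{i}|p_{i}(r)|\ll T_{k}+\frac{r^{2}}{T_{k+1}}\ll\sqrt{R_{k}}.
\]
Therefore
\[
n_{0}(r)+q(r)\ge\frac{AR_{k}}{2\pi}-c_{k}-O(\sqrt{R_{k}})=\frac{AR_{k}}{2\pi\log R_{k}}-O(\sqrt{R_{k}}).
\]
In both cases $n_{0}(r)+q(r)\ge r^{3/4}$ when $r$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: oscillation}]
Apply Lemma \ref{lem: basic} to this pair, and then Theorem \ref{th: discretization} with $y_{j}=j$. Here $Y(t)=\lfloor t\rfloor$. The function $M$ jumps by at least $2\pi c_{k}/L_{k}$ at $R_{k}$, so \eqref{eq: count r} gives, for large $k$,
\[
m(R_{k})\ge\frac{2\pi c_{k}}{L_{k}}-1=\Bigl(\frac A2+o(1)\Bigr)\frac{R_{k}}{\log R_{k}}.
\]
With Theorem \ref{th: upper}, this proves \eqref{eq: omega m}.

It remains to evaluate the integral in \eqref{eq: psi basic}. Only $O(\log u)$ blocks meet $[0,u]$. In \eqref{eq: Fk} we integrate the factor $\cos(R_{k}v)$ by parts. Since $c_{k}\ll R_{k}$, each $F_{k}$ contributes $O(\e^{u/2})$. An integration by parts also gives
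\[
\int_{0}^{u}2\sinh(v/2)E_{k}(v)\dif v=2\eps T_{k}\sinh(u/2)\,\kappa\bigl(T_{k}(u-v_{k})\bigr)+O(\e^{u/2}).
\]
Choose $t_{0}$ with $\kappa(t_{0})>0$, and let $u=v_{k}\pm t_{0}/T_{k}$. Since $T_{k}=\e^{v_{k}/4}$, we find
\[
\psi(\e^{u})-\e^{u}=\bigl(\pm\eps\kappa(t_{0})+o(1)\bigr)\e^{3u/4},\qquad k\to\infty.
\]
This is \eqref{eq: omega psi}.
\end{proof}

\section{The weighted example of large area}
\label{sec: large}

In this section we prove Theorem \ref{th: systole}. All implied constants are absolute. The density $r\tanh(\pi r)$ has a double zero at the origin, so we must remove the short lengths in a way that preserves two moments.

Define $V>0$ and $c_{0}>0$ by
\[
\int_{0}^{V}v\e^{v/2}\dif v=8,\qquad c_{0}=2+\frac12\int_{0}^{V}\e^{v/2}\dif v.
\]
The signed measure
\[
\mathrm{d}\theta=c_{0}\delta_{0}-\e^{v/2}\mathbf{1}_{(-\infty,0)}(v)\dif v-\tfrac12\e^{v/2}\mathbf{1}_{[0,V]}(v)\dif v
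\]
on $\R$ satisfies $\int\mathrm{d}\theta=\int v\dif\theta=0$. Hence
\begin{equation}
\label{eq: theta}
\Bigl|\int\e^{\I rv}\dif\theta(v)\Bigr|\ll\min(r^{2},1)\ll r\tanh(\pi r).
\end{equation}

Let $\eta>0$ be a small absolute constant, to be fixed below, and define $U$ by $\e^{U/2}=\eta A$. Put
\[
K=(c_{0}+U^{-2})\,\e^{U/2}\,\frac{\sinh(U/2)}{U},\qquad G(u)=2\cosh(u/2)\mathbf{1}_{[U,\infty)}(u)-\tfrac12\e^{u/2}\mathbf{1}_{[U,U+V]}(u).
\]
We take $\mathrm{d}\nu=K\delta_{U}+\MI G(u)\dif u$ and $\mathrm{d}\sigma=s(r)\dif r$, where
\[
s(r)=\frac{A}{2\pi}r\tanh(\pi r)+\frac{K}{\pi}D(U,r)+\frac1\pi\int_{0}^{\infty}\bigl(G(u)-2\cosh(u/2)\bigr)\cos(ru)\dif u.
\]
Then \eqref{eq: weighted} holds, by \eqref{eq: cosine}, \eqref{eq: kernel}, and \eqref{eq: inverse}. Take $\nu_{0}=0$. Since $K\asymp\e^{U}/U$, the bounds \eqref{eq: density} with $u_{0}=U$ give \ref{H1} and \ref{H2} when $A$ is large.

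We turn to \ref{H3}. The terms with $k\ge2$ in $KD(U,r)$ contribute $O(KU\e^{-U})=O(1)$. Also,
\[
\int_{0}^{U}2\cosh(u/2)\cos(ru)\dif u=\int_{-\infty}^{U}\e^{u/2}\cos(ru)\dif u+O(1).
\]
It follows that
\[
s(r)=\frac{A}{2\pi}r\tanh(\pi r)+\frac{\eta A}{\pi}\int\cos\bigl(r(U+v)\bigr)\dif\theta(v)+\frac{\eta A}{\pi U^{2}}\cos(rU)+O(1).
\]
For $r\ge1/U$ we have $r\tanh(\pi r)\gg(1+r)/U^{2}$. By this and \eqref{eq: theta}, we can fix $\eta$ so that the second term is always at most a quarter of the first in absolute value, and so that the same holds for the third term when $r\ge1/U$. When $r\le1/U$, the third term is at least $\eta A/(2\pi U^{2})$. Thus, for large $A$,
\[
s(r)\gg\frac{A(1+r)}{U^{2}},\qquad r\ge0.
\]
Since $U\sim2\log A$, this implies \ref{H3}.

Apply Theorem \ref{th: discretization} with $y_{j}=j$. We have $B(u)=0$ for $u<U$ and $B(U)=K$. By \eqref{eq: count l}, the shortest length is $U=2\log A+2\log\eta$, and its multiplicity is $\lfloor K\rfloor\gg A^{2}/\log A$. This proves Theorem \ref{th: systole}.

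\section{Discretization: proof of Theorem \ref{th: discretization}}
\label{sec: discretization}

We first show that the errors made by rounding can be represented by small densities. The error in the lengths is moved entirely to the spectral side. The error in the eigenvalues is split into a slowly oscillating part, which stays on the spectral side, and a rapidly oscillating part, which is moved to the side of the lengths. In the next two lemmas the implied constants are absolute.

\begin{lemma}
\label{lem: length error}
Let $\beta$ be the distribution function of a signed measure supported in $[2,\infty)$. Suppose that $|\beta|\le1$ and that the variation of $\beta$ on $[0,u]$ is at most $3\e^{u}$ for all $u$. Then
\begin{equation}
\label{eq: a1}
a_{1}(r)=-\frac1\pi\int_{1}^{\infty}\beta(\ell)\,\partial_{\ell}D(\ell,r)\dif\ell
\end{equation}
satisfies $a_{1}(r)\ll(1+r)^{1/2}\log(2+r)$, and for all test functions
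\[
\int W\phi\dif\beta=\int_{0}^{\infty}\hphi(r)a_{1}(r)\dif r.
\]
\end{lemma}

\begin{proof}
For $\ell\ge1$ we have $D(\ell,r)\ll\ell\e^{-\ell/2}$ and $\partial_{\ell}D(\ell,r)\ll(1+r)\ell\e^{-\ell/2}$. The function $W\phi$ is smooth on $[1,\infty)$ and vanishes for large $\ell$. So $\int W\phi\dif\beta=-\int_{1}^{\infty}(W\phi)'(\ell)\beta(\ell)\dif\ell$, and the identity follows from \eqref{eq: kernel} and Fubini's theorem.

Split the integral \eqref{eq: a1} at $\Lambda=1+\log(1+r)$. The range $\ell>\Lambda$ contributes $O((1+r)\Lambda\e^{-\Lambda/2})$. After an integration by parts, the other range contributes
\[
\ll1+\int_{[1,\Lambda]}\ell\e^{-\ell/2}\,|\mathrm{d}\beta(\ell)|\ll\Lambda\e^{\Lambda/2}.
\]
Both bounds have the required size.
\end{proof}

Fix a test function $\omega$ with $0\le\omega\le1$ and $\omega=1$ on $[-1,1]$. For integers $n\ge0$ put
\[
Q_{n}=U(1+n)^{1/6},\qquad\omega_{n}(u)=\omega(u/Q_{n}),\qquad J_{n}(x)=\frac{Q_{n}}{2\pi}\,\widehat\omega(Q_{n}x).
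\]

\begin{lemma}
\label{lem: spectral error}
Let $U\ge1$, and let $\alpha$ be measurable on $[0,\infty)$ with $|\alpha(r)|\le2\sqrt{1+r}$. For $s,u\ge0$ define
\begin{align}
a_{2}(s)&=-\sum_{n\ge0}\int_{n}^{n+1}\bigl(J_{n}'(r-s)+J_{n}'(r+s)\bigr)\alpha(r)\dif r,\label{eq: a2}\\
H(u)&=2u\sum_{n\ge0}\bigl(1-\omega_{n}(u)\bigr)\int_{n}^{n+1}\alpha(r)\sin(ru)\dif r.\label{eq: H}
\end{align}
Then $a_{2}(s)\ll U(1+s)^{2/3}$, $H(u)\ll u^{10}$, and $H=0$ on $[0,U]$. For all test functions,
\begin{equation}
\label{eq: splitting}
-\int_{0}^{\infty}\hphi\,'(r)\alpha(r)\dif r=\int_{0}^{\infty}\hphi(s)a_{2}(s)\dif s+\int_{0}^{\infty}\phi(u)H(u)\dif u.
\end{equation}
\end{lemma}

\begin{proof}
The $n$-th term of \eqref{eq: H} vanishes unless $Q_{n}<u$. This requires $u>U$ and $1+n<u^{6}$. Including the factor $2u$, each such term is $O(u\sqrt{1+n})=O(u^{4})$. This proves the assertions about $H$.

For $r,s\ge0$ we have
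\[
J_{n}'(r\pm s)\ll Q_{n}^{2}(1+Q_{n}|r-s|)^{-2}.
\]
Hence each term of \eqref{eq: a2} with $|n-s|\le2$ is $O(Q_{n}\sqrt{1+n})=O(U(1+s)^{2/3})$. The other terms contribute
\[
\ll\sum_{|n-s|>2}\frac{\sqrt{1+n}}{|n-s|^{2}}\ll\sqrt{1+s}.
\]
These bounds hold with absolute values inside the sum and the integrals.

To prove \eqref{eq: splitting}, write $\phi=\phi\omega_{n}+\phi(1-\omega_{n})$ in the part of the integral where $n\le r<n+1$. We have
\begin{align*}
\widehat{\phi\omega_{n}}(r)&=\int_{0}^{\infty}\hphi(s)\bigl(J_{n}(r-s)+J_{n}(r+s)\bigr)\dif s,\\
\hphi(r)-\widehat{\phi\omega_{n}}(r)&=2\int_{0}^{\infty}\phi(u)\bigl(1-\omega_{n}(u)\bigr)\cos(ru)\dif u.
\end{align*}
Differentiate these formulas in $r$, integrate them against $-\alpha(r)$ over $[n,n+1)$, and sum over $n$. The bounds above justify the interchanges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: discretization}]
Let $\mathcal{K}$ be the set of pairs $(a,b)$ of real measurable functions on $[0,\infty)$ such that, almost everywhere,
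\[
|a(r)|\le\tfrac12C_{0}U(1+r)^{2/3},\qquad|b(u)|\le\tfrac12\e^{2u/3}\mathbf{1}_{[U,\infty)}(u).
\]
This is a bounded, closed, convex subset of the separable Hilbert space $L^{2}(\e^{-r}\mathrm{d}r)\oplus L^{2}(\e^{-2u}\mathrm{d}u)$. In the weak topology it is therefore compact and metrizable.

For $(a,b)\in\mathcal{K}$ define $M$ and $B$ by \eqref{eq: MB}. By \ref{H3}, the function $M$ is non-negative and strictly increasing, and $M(r)\le\frac32\sigma[0,r]\le C_{\sigma}(1+r)^{2}$ for some $C_{\sigma}\ge1$ independent of $(a,b)$. By \ref{H1} and \ref{H2}, the function $B$ is non-decreasing and $B(u)\le\frac32\e^{u}$. It is strictly increasing on $[U,\infty)$, and on $[0,U]$ it does not depend on $(a,b)$.

We modify $Y$ on a bounded set. Let $\delta=C_{\sigma}^{-1/4}$, and for $t\ge0$ let $Y^{*}(t)$ be the median of the three numbers
\[
\bigl\lfloor\max(0,t-\delta t^{1/4})\bigr\rfloor,\qquad Y(t),\qquad\bigl\lfloor t+\delta t^{1/4}\bigr\rfloor.
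\]
The function $Y^{*}$ is non-decreasing and right-continuous, it takes non-negative integer values, and $|Y^{*}(t)-t|\le1+\delta t^{1/4}$. By \eqref{eq: ruler} we have $Y(t)=t+o(t^{1/4})$, so $Y^{*}(t)=Y(t)$ for large $t$.

The rounding errors are
\[
\alpha(r)=Y^{*}(M(r))-M(r),\qquad\beta(u)=\lfloor B(u)\rfloor-B(u).
\]
They satisfy the hypotheses of Lemmas \ref{lem: spectral error} and \ref{lem: length error}, respectively. With $a_{1}$, $a_{2}$, and $H$ as in those lemmas, define
\[
\Phi(a,b)=(a_{1}-a_{2},\ \MI H).
\]
We have $a_{1}-a_{2}\ll U(1+r)^{2/3}$ and $\MI H\ll u^{9}\e^{u/2}$, and $\MI H$ vanishes on $[0,U]$. The implied constants are absolute and do not depend on $C_{0}$. Since $U\ge C_{0}$, the map $\Phi$ sends $\mathcal{K}$ into itself if $C_{0}$ is a sufficiently large absolute constant.

We check that $\Phi$ is weakly continuous. Suppose that $(a^{(i)},b^{(i)})\to(a,b)$ weakly in $\mathcal{K}$. Then $M^{(i)}\to M$ and $B^{(i)}\to B$ pointwise. Since $M$ is strictly increasing, $M(r)$ is a point of discontinuity of $Y^{*}$ for at most countably many $r$. Thus $\alpha^{(i)}\to\alpha$ almost everywhere. In the same way $\beta^{(i)}\to\beta$ almost everywhere on $[U,\infty)$, while $\beta^{(i)}=\beta$ on $[0,U]$. Dominated convergence in \eqref{eq: a1}, \eqref{eq: a2}, and \eqref{eq: H} shows that $\Phi(a^{(i)},b^{(i)})\to\Phi(a,b)$ pointwise. All these pairs lie in $\mathcal{K}$, so they also converge in norm.

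By the Schauder--Tychonoff theorem, $\Phi$ has a fixed point $(a,b)$. For this point, let $\widetilde\sigma$ and $\widetilde\nu$ be the measures with distribution functions $Y^{*}(M(r))$ and $\nu_{0}[0,u]+\lfloor B(u)\rfloor$. Both are infinite sums of unit point masses, $\widetilde\sigma[0,r]\ll(1+r)^{2}$, and
\[
\mathrm{d}\widetilde\sigma-\mathrm{d}\sigma=a\dif r+\mathrm{d}\alpha,\qquad\mathrm{d}\widetilde\nu-\mathrm{d}\nu=b\dif u+\mathrm{d}\beta.
\]
Here $\mathrm{d}\alpha$ includes an atom of mass $\alpha(0)$ at $0$, so that $\int\hphi\dif\alpha=-\int_{0}^{\infty}\hphi\,'(r)\alpha(r)\dif r$. Since $a=a_{1}-a_{2}$ and $b=\MI H$, the two lemmas and \eqref{eq: inverse} give
\begin{align*}
\int\hphi\dif(\widetilde\sigma-\sigma)&=\int_{0}^{\infty}\hphi(r)a_{1}(r)\dif r+\int_{0}^{\infty}\phi(u)H(u)\dif u\\
&=\int W\phi\dif\beta+\int_{0}^{\infty}W\phi(u)\,b(u)\dif u=\int W\phi\dif(\widetilde\nu-\nu).
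\end{align*}
Hence $(\widetilde\sigma,\widetilde\nu)$ satisfies \eqref{eq: weighted}. It is a Selberg system with $\lambda_{1}\ge1/4$ for which \eqref{eq: count r} and \eqref{eq: count l} hold.

Finally, the function $\Delta(u)=(\widetilde\nu-\nu)[0,u]$ vanishes for $u<2$ and is $O(u^{9}\e^{u/2})$. By partial summation,
\[
\psi(\e^{u})-\psi_{\nu}(\e^{u})=2\sum_{k\le u/2}\int_{[0,u/k]}\ell\dif\Delta(\ell)\ll\sum_{k\ge1}\Bigl(\frac uk\Bigr)^{10}\e^{u/(2k)}\ll u^{10}\e^{u/2}.
\]
This is \eqref{eq: psi transfer}.
\end{proof}

\appendix

\section{The upper bounds: proof of Theorem \ref{th: upper}}
\label{appendix}

Fix a Selberg system with $\lambda_{1}\ge1/4$, so that $r_{0}=\I/2$ and $r_{j}\ge0$ for $j\ge1$. Implied constants may depend on the system. Let $\gamma$ be the measure with a mass $\ell_{n}/\sinh(k\ell_{n}/2)$ at $k\ell_{n}$ for each pair $(n,k)$. The last term of \eqref{eq: trace} is then $\int\phi\dif\gamma$.

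Apply \eqref{eq: trace} to $\phi(v)=\omega(v-u)+\omega(v+u)$, with $\omega$ as in Section \ref{sec: discretization}. On the real line $|\hphi|\le2|\widehat\omega|$, and $\hphi(\I/2)\ll\e^{u/2}$. Hence
\begin{equation}
\label{eq: gamma}
\gamma[u,u+1]\ll\e^{u/2},\qquad u\ge0.
\end{equation}

Let $\rho$ and $w=\widehat\rho^{\,2}$ be as in Section \ref{sec: fixed}, and put $\chi=\rho*\rho$. For large $T$ let $L=2\log(T/\log T)$. For $t\ge0$, the test function $\phi(u)=2L^{-1}\chi(u/L)\cos(tu)$ has $\hphi(r)=w(L(r-t))+w(L(r+t))$. By \eqref{eq: gamma}, both $\int\phi\dif\gamma$ and $\hphi(\I/2)$ are $O(\e^{L/2}/L)$. Since $\int w=2\pi\int\rho^{2}$, we obtain
\begin{equation}
\label{eq: local}
\sum_{j\ge1}w\bigl(L(r_{j}-t)\bigr)\le\frac{At}{L}\int_{\R}\rho(u)^{2}\dif u+O_{\rho}\Bigl(\frac{T}{\log^{2}T}\Bigr).
\end{equation}
Take $t=T$. We can choose $\rho$ with $\int\rho^{2}$ arbitrarily close to $1$, so $m(T)\le(A/2+o(1))T/\log T$.

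Now fix $\rho$. Since $w\gg1$ on $[-1,1]$, the bound \eqref{eq: local} also gives
\begin{equation}
\label{eq: window}
\#\{j\ge1:|r_{j}-t|\le1/L\}\ll(T+t)/L.
\end{equation}
Apply \eqref{eq: trace} to
\[
\phi(u)=\frac{\sin(Tu)}{\pi u}\,\frac{\chi(u/L)}{\chi(0)}.
\]
For $r\ge0$ we have $\hphi(r)=\mathbf{1}_{[0,T]}(r)+O((1+L|r-T|)^{-4})$. By \eqref{eq: window}, the terms with $j\ge1$ sum to $N(T)+O(T/L)$. The integral term equals $AT^{2}/(4\pi)+O(T/L)$. Both $\hphi(\I/2)$ and $\int\phi\dif\gamma$ are $O(\e^{L/2})=O(T/\log T)$. This proves the second estimate in \eqref{eq: classical}.

In particular, $[t,t+1]$ contains $O(1+t)$ of the $r_{j}$. Let $u\ge2$ and $0<\delta<1$. Let $\phi_{\pm}$ be the convolution of the indicator of $\{|v|\le u\pm\delta\}$ with $\delta^{-1}\rho(\cdot/\delta)$. Then $\phi_{-}\le\mathbf{1}_{[-u,u]}\le\phi_{+}$, and the Fourier transform of $\phi_{\pm}$ is $2r^{-1}\sin((u\pm\delta)r)\,\widehat\rho(\delta r)$. So \eqref{eq: trace} yields
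\[
\gamma[0,u]=4\sinh(u/2)+O\bigl(\delta\e^{u/2}+u+\delta^{-1}\bigr).
\]
Take $\delta=\e^{-u/4}$. By partial summation,
\[
\psi(\e^{u})=\int_{[0,u]}2\sinh(v/2)\dif\gamma(v)=\e^{u}+O(\e^{3u/4}),
\]
which is the first estimate in \eqref{eq: classical}. \qed

\end{document}
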